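\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\e}{\varepsilon}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
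\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Crossed products of rotation algebras for all angles]{Crossed products of rotation algebras by infinite cyclic subgroups of $SL_2(\Z)$: the classification for all angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the crossed products $\cA_\theta\rtimes_A\Z$, where $\theta$ is any real number and $A\in SL_2(\Z)$ has infinite order, up to isomorphism and up to Morita equivalence. The irrational case is due to B\"onicke, Chakraborty, He and Liao. For rational $\theta$ and hyperbolic $A$ we show that a complete isomorphism invariant consists of $\pm\theta$ modulo $\Z$, the trace of $A$, and the Smith normal form of $I-A^{-1}$. As a consequence, arbitrarily many pairwise non-isomorphic torsion-free polycyclic groups can have the same group $C^*$-algebra.
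\end{abstract}

\maketitle

\section{Introduction}

The rotation algebra $\cA_\theta$ of a real number $\theta$ is the universal $C^*$-algebra with two unitary generators subject to $U_2U_1=e^{2\pi i\theta}U_1U_2$. Put $U_\ell=e^{\pi imn\theta}U_1^mU_2^n$ for $\ell=(m,n)\in\Z^2$. The formula
$$\alpha_A(U_\ell)=U_{A\ell}$$
defines the action of $SL_2(\Z)$ found by Watatani \cite{Wat} and Brenken \cite{Bre}, and $\cA_\theta\rtimes_A\Z$ denotes the crossed product by $\alpha_A$. For integer matrices, $M\sim_{eq}M'$ means that $M$ and $M'$ have the same Smith normal form.

B\"onicke, Chakraborty, He and Liao \cite{BCHL} classified these crossed products for irrational $\theta$ and $A$ of infinite order. The algebras are then simple, and the isomorphisms come from Elliott's program. For rational $\theta$ they have a separating family of finite-dimensional representations, and less is known. Farsi and Watling \cite{FW} settled the case $\tr A=2$ and found necessary conditions in general; see also \cite{Note}. Chakraborty and Kundu \cite{CK} showed that for a fixed matrix all rational angles give Morita equivalent algebras. The obstacle, pointed out in \cite{Note}, is to produce isomorphisms which do not come from a conjugacy of matrices. We do this here and complete the classification.

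Write $A\approx B$ if $\tr A=\tr B$ and $I-A^{-1}\sim_{eq}I-B^{-1}$, and if in addition $I+A\sim_{eq}I+B$ when the common trace is $-2$.

\begin{thm}\label{thm:iso}
Let $\theta,\theta'\in\R$ and let $A,B\in SL_2(\Z)$ have infinite order. Then $\cA_\theta\rtimes_A\Z\cong\cA_{\theta'}\rtimes_B\Z$ if and only if one of the following holds:
\begin{enumerate}
\item $\theta$ is irrational, $\theta'=\pm\theta\pmod\Z$, and $I-A^{-1}\sim_{eq}I-B^{-1}$;
\item $\theta$ is rational, $\theta'=\pm\theta\pmod\Z$, $A\approx B$, and $\tr A\ne2$;
\item $\theta$ and $\theta'$ are rational with the same denominator, $A\approx B$, and $\tr A=2$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:morita}
With the same hypotheses, $\cA_\theta\rtimes_A\Z$ and $\cA_{\theta'}\rtimes_B\Z$ are Morita equivalent if and only if one of the following holds:
\begin{enumerate}
\item $\theta$ and $\theta'$ are irrational and lie in one $GL_2(\Z)$-orbit, and $I-A^{-1}\sim_{eq}I-B^{-1}$;
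\item $\theta$ and $\theta'$ are rational and $A\approx B$.
\end{enumerate}
\end{thm}

Part (1) of both theorems is the result of \cite{BCHL}. The main new assertion is that condition (2) is sufficient when $A$ is hyperbolic, that is, when $|\tr A|>2$. For $\theta=0$ it is a statement about group $C^*$-algebras.

\begin{cor}\label{cor:groups}
For hyperbolic $A,B\in SL_2(\Z)$, we have $C^*(\Z^2\rtimes_A\Z)\cong C^*(\Z^2\rtimes_B\Z)$ if and only if $\tr A=\tr B$ and the two groups have isomorphic abelianizations. In particular, for odd $m\ge3$ the groups $\Z^2\rtimes_{A_d}\Z$, where $d$ runs over the positive divisors of $m$ and
$$A_d=\begin{pmatrix}-1&-m^2/d\\ d&m^2-1\end{pmatrix},$$
are pairwise non-isomorphic and have isomorphic $C^*$-algebras.
\end{cor}

A group is $C^*$-superrigid if its reduced $C^*$-algebra determines it. Finitely generated torsion-free two-step nilpotent groups have this property \cite{ER}. The first torsion-free groups without it are free products, found recently by Curda, Hua and Slutsky \cite{CHS}. As far as we know, Corollary \ref{cor:groups} gives the first amenable torsion-free examples. They are fundamental groups of closed $3$-manifolds.

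The proof in the hyperbolic case has two halves. The first is dynamical (Theorem \ref{thm:dyn}). For two hyperbolic automorphisms with the same invariants, we construct an equivariant bijection between their periodic points which is continuous in both directions up to arbitrarily small errors. Here a set counts as small if every periodic orbit visits it less often than it visits any ball of a given small radius. The construction combines the marker method of Krieger \cite{Kri} with an alternating approximation scheme modelled on Ornstein's \cite{Orn}.

In the second half this bijection identifies the completions of the two crossed products in a topology defined by Cuntz comparison, and we lift the identification to the algebras (Theorem \ref{thm:lift}). The lifting follows the strategy of Schafhauser \cite{Sch} and of \cite{CGSTW}, with the trace-kernel ideal replaced by an ideal of sequences that are small in the Cuntz semigroup. This way of measuring errors recalls the large subalgebras of Phillips \cite{Phi}. An extension built from Cauchy sequences, for a different topology, appears in the work of Bouwen and Gabe \cite{BG}.

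Section 2 collects the facts we need about rational rotation algebras and toral automorphisms. Section 3 constructs the bijection, and Section 4 proves the lifting theorem. The two are combined in Section 5, and Section 6 deduces the results stated above.

\section{Preliminaries}

\subsection{Rational rotation algebras}

\begin{lem}\label{lem:corner}
Let $\theta=p/q$ in lowest terms, let $A\in SL_2(\Z)$, and let $S$ be the automorphism of $\T^2$ dual to $A$. Then
$$\cA_\theta\rtimes_A\Z\cong PM_k(C(\T^2)\rtimes_S\Z)P,$$
where $P\in M_k(C(\T^2))$ is a projection of rank $q$ whose Chern number $c$ is prime to $q$. One can take $|c|$ to depend only on $\pm\theta$ modulo $\Z$.
\end{lem}
\begin{proof}
The unitaries $Z_\ell=(-1)^{pq(m+n+mn)}U_{q\ell}$ satisfy $Z_\ell Z_{\ell'}=Z_{\ell+\ell'}$ and identify the center with $C(\T^2)$. The integer $m+n+mn$ is even exactly when $\ell\in2\Z^2$, so $\alpha_A(Z_\ell)=Z_{A\ell}$. By \cite{Rie}, $\cA_\theta\cong\End(E)$ for a bundle $E$ over $\T^2$ of rank $q$ and Chern number prime to $q$. Isomorphic rotation algebras can be described by the same bundle, up to a homeomorphism of $\T^2$.

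The automorphism $\alpha_A$ is implemented by an isomorphism $S^*E\cong E\otimes L$ for some line bundle $L$. Since $S$ preserves orientation, comparing Chern numbers shows that $L$ is trivial. Let $P$ be a projection with range $E$ and let $u$ be the canonical unitary of $C(\T^2)\rtimes_S\Z$. There is then a partial isometry $v$ over $C(\T^2)$ such that $vu$ is a unitary in the corner and implements $\alpha_A$. The corner is generated by $\End(E)$ and $vu$, and the dual action shows that it is the crossed product.
\end{proof}

\subsection{Hyperbolic automorphisms}

We use the basic theory of hyperbolic automorphisms and of shifts of finite type freely; see \cite{KH,LM}. Let $S\in SL_2(\Z)$ be hyperbolic with spectral radius $\lambda$, acting on $X=\R^2/\Z^2$. The letter $C$ denotes varying constants which depend only on the automorphisms under consideration. There is $c_*>0$ such that $\dist(x,x')\le C\lambda^{-m}$ whenever $\dist(S^ix,S^ix')\le c_*$ for $|i|\le m$. The group $\Delta$ of points homoclinic to $0$ is dense and isomorphic to $\Z^2$. For $\zeta\in\Delta$, the points $S^i\zeta$ tend to $0$ exponentially as $|i|\to\infty$.

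The finite group $G=\ker(S-I)$ acts by translations, so $\Gamma=\Z\times G$ acts on $X$. Orbits and equivariance refer to $\Gamma$, and a \emph{subsystem} is a closed $\Gamma$-invariant set. The sequence $(S^ix)_i$ is the \emph{trajectory} of $x$, and $x$ \emph{visits} $U$ at time $i$ if $S^ix\in U$. For $n\geq 1$ and $a\in G$ put
$$X_{n,a}=\{x:S^nx=x+a\}.$$
This set has $N_n=|\det(S^n-I)|$ elements, and $C^{-1}\lambda^n\le N_n\le C\lambda^n$. The \emph{period} of $x$ is the least $n$ such that $x$ lies in some $X_{n,a}$, and $\Per X$ is the set of periodic points. A point of $X_{n,a}$ is \emph{primitive} if its period is $n$. By induction on $n$, the number of primitive points of $X_{n,a}$ depends only on $\tr S$, $G$, $n$ and $a$. At most $Cn\lambda^{n/2}$ points are not primitive. Solving a linear equation gives, for each $x\in X$, a point $x'\in X_{n,a}$ with
\begin{equation}\label{eq:close}
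\dist(S^ix,S^ix')\le C(\lambda^{-i}+\lambda^{i-n})\qquad(0\le i\le n).
\end{equation}

For $x,x'\in X_{n,a}$ and a function $f$ we write
$$d(x,x')=\sum_{0\le i<n}\dist(S^ix,S^ix'),\qquad f[x]=\frac1{|G|}\sum_{b\in G}\sum_{0\le i<n}f(S^ix+b),$$
and $U[x]=1_U[x]$ for a set $U$. A point within distance $R$ of $x$ is determined by the at most $CR$ times at which it is not $c_*/2$-close to $x$, together with its approximate position at those times. Hence
\begin{equation}\label{eq:ball}
\#\{x'\in X_{n,a}:d(x,x')\le R\}\le(en/R)^{CR}\qquad(0<R\le n).
\end{equation}

Let $\nu_\rho(x)$ be the minimum of $B[x]$ over all open balls $B$ of radius $\rho$. A set $U$ is \emph{$\rho$-small} if $U[x]\le\nu_\rho(x)$ for every periodic $x$. The following facts are immediate.
\begin{itemize}
\item Given $\rho$ and $m$, we have $m\nu_{\rho'}\le\nu_\rho$ for small $\rho'$.
\item Given a nonzero continuous $v\ge0$, we have $\nu_\rho\le v[\,\cdot\,]$ for small $\rho$.
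\item Given $n$, the function $\nu_\rho$ vanishes on points of period at most $n$ for small $\rho$.
\item If the trajectory of $x_*$ is dense enough in terms of $\rho$, then all sufficiently small neighbourhoods of $x_*+G$ are $\rho$-small.
\end{itemize}

\subsection{Symbolic coding}

Take a long stable segment through a point with dense forward trajectory and a long unstable segment through a point with dense backward trajectory. Let $\partial$ be the union of their $G$-translates. The closures of the components of $X\setminus\partial$ are called \emph{cells}. We arrange that they have diameter less than $c_*/2$ and that $G$ permutes them freely. Every ball contains the image, under some power of $S$, of a neighbourhood of any one of the segments. So every point of $\partial$ has a dense trajectory, and $\partial$ has $\rho$-small neighbourhoods for every $\rho$.

Let $\tX$ be the closure of the set of itineraries of points whose trajectory misses $\partial$. It is a subshift with a factor map $\pi:\tX\to X$, and a point whose trajectory misses $\partial$ has only one preimage. We therefore regard every proper subsystem of $X$, and every periodic point, as lying in $\tX$. The shift is again denoted by $S$. A function of finitely many symbols is locally constant on $X$ away from finitely many translates of $\partial$. This gives:
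\begin{equation}\label{eq:thin}
\parbox{0.85\textwidth}{for $f\in C(\tX)$ and $\e,\rho>0$ there is a Lipschitz function $f'$ on $X$ such that $\|f'\|\le\|f\|$ and $\{x\in\Per X:|f(x)-f'(x)|>\e\}$ is $\rho$-small.}
\end{equation}
Two cells are \emph{far} if they are disjoint. By expansiveness, $d(x,x')$ is comparable, up to a factor $C$, to the number of $i\in[0,n)$ for which $x_i$ and $x_i'$ are far. As $G$ acts freely on words, all local choices below can be made $G$-equivariantly, and we always make them so.

A \emph{basic set} is a proper subsystem which is a mixing shift of finite type. The $k$-th \emph{Markov approximation} of a subshift consists of the sequences all of whose words of length $k$ occur in it.

\begin{lem}\label{lem:basic}
Every proper subsystem is contained in a basic set.
\end{lem}
\begin{proof}
A proper subsystem $F$ has positive distance from $\partial$. A sequence in a high Markov approximation of $F$ defines a pseudo-orbit, and the point shadowing it stays near $F$ and has that sequence as its itinerary. So high Markov approximations are again proper subsystems. We may thus assume that $F$ is of finite type and contains $G$. Add finitely many heteroclinic orbits joining $0$ to each irreducible component, in both directions. The result is a proper chain transitive subsystem with a fixed point, so its high Markov approximations are basic sets.
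\end{proof}

\begin{lem}\label{lem:push}
Given $\rho$ and $\ell$, there are a $G$-invariant $\rho$-small clopen set $U\subset\tX$, a basic set $X_1$, and a continuous equivariant map $s:\tX\to X_1$ with these properties. Visits to $U$ are at least $\ell$ apart. If $x$ never visits $U$, then $s(x)=x$. The cells $s(x)_i$ and $x_i$ are far only if $x$ visits $U$ within time $C$ of $i$.
\end{lem}
\begin{proof}
Fix $\zeta\in\Delta\setminus2\Delta$. Choose $x_*\in2\Delta$ with a sufficiently dense trajectory, and let $U$ be a small $G$-invariant clopen neighbourhood of $x_*+G$. Put
$$s(x)=\pi(x)+\sum_{t:\,S^tx\in U}S^{-t}\zeta.$$
By Lemma \ref{lem:basic} it only remains to show that $s$ omits $x_*$. Suppose that $s(x)=x_*$. Then $x$ visits $U$ at some time $t$, since otherwise $x=x_*\in U$. As $U$ shrinks, the visits to $U$ move far apart, so $S^tx_*$ is arbitrarily close to $x_*+\zeta+G$. But the closure of the trajectory of $x_*$ lies in $2\Delta$, which is disjoint from this finite set.
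\end{proof}

\begin{lem}\label{lem:switch}
Let $U,X_1,s$ be as above, and let $X_0\supset X_1$ be a basic set determined by its words of length $2k+1$. Let $\Omega$ be a subshift with a free action of $G$ on its alphabet, and let $\xi:\Omega\to\tX$ be continuous and equivariant. Let $E\subset\Omega$ be a $G$-invariant clopen set containing every $w$ for which $\xi(w)[-k,k]$ is not an $X_0$-word. Then there are $R$ and a continuous equivariant $\xi':\Omega\to X_0$ such that:
\begin{enumerate}
\item $\xi'(w)_i=s\xi(w)_i$ if $w$ visits $E$ at time $i$, and $\xi'(w)_i=\xi(w)_i$ if $w$ does not visit $E$ within time $R$ of $i$;
\item for periodic $w$, the distance $d(\xi w,\xi'w)$ is at most $C$ times the number of visits of $\xi(w)$ to $U$, per period, which occur within time $R$ of a visit of $w$ to $E$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\gamma$ be such that any two $X_0$-words can be joined by a word of length $\gamma$, and let $L$ be large. Use $\xi(w)$ in the middle of each maximal $E$-free time interval longer than $3L$, and use $s\xi(w)$ outside these intervals. The transitions are made in the first and last $L$ places of the interval. If such a collar contains a long stretch in which $\xi(w)$ does not visit $U$, then $\xi(w)$ and $s\xi(w)$ agree there on $2k+1$ consecutive places, and we switch from one to the other. Otherwise the collar contains at least $\gamma$ visits to $U$, and we insert a joining word. In both cases the number of far times is bounded as required.
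\end{proof}

\subsection{Counting and matching}

A proper subsystem has entropy less than $\log\lambda$. So for some $c>0$ it contains at most $e^{-cn}N_n$ points of $X_{n,a}$ when $n$ is large. In the other direction, the map $s$ of Lemma \ref{lem:push} moves points of $X_{n,a}$ by at most $Cn/\ell$. With \eqref{eq:ball} this gives:
\begin{equation}\label{eq:many}
\text{for each $c>0$, some basic set contains at least $e^{-cn}N_n$ points of every $X_{n,a}$.}
\end{equation}

\begin{lem}\label{lem:isop}
For each $\delta>0$ there is $c>0$ with the following property for all large $n$. If $F\subset X_{n,a}$ is nonempty and $F^+$ is its $\delta n$-neighbourhood, then either
\begin{enumerate}
\item $F^+$ contains at least $e^{cn}|F|$ points at distance more than $cn$ from every non-primitive point, or
\item $F^+$ contains all but at most $e^{-cn}N_n$ points of $X_{n,a}$.
\end{enumerate}
\end{lem}
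\begin{proof}
Fix a Markov partition of small diameter. To each of its words of length $n$ assign a point of $X_{n,a}$, by applying \eqref{eq:close} to a point of the cylinder. If the cylinder meets $X_{n,a}$, take that point. This map is onto. It is at most $C$-to-one, because cylinders and Bowen balls both have area comparable to $\lambda^{-n}$. Words at Hamming distance $j$ give points at distance at most $C(j+1)$.

The measure of maximal entropy is a mixing Markov chain, so it has exponential concentration for the Hamming distance \cite{Mar}. Hence there is $c_1>0$ such that any two subsets of $X_{n,a}$ with at least $e^{-c_1n}N_n$ elements are within distance $\delta n$. This gives (2) if $|F|\ge e^{-c_1n}N_n$.

Otherwise choose one word for each point of $F$, and divide $[0,n)$ into $q\ge4$ nearly equal intervals, with $q$ large in terms of $\delta$. By the Loomis--Whitney inequality \cite{LW}, for one of these intervals $J$ the words have at least $|F|^{1-1/q}$ restrictions to the complement of $J$. Each restriction has at least $\lambda^{n/q}/C$ extensions, and they all give points of $F^+$. This makes at least $e^{c_1n/q}|F|/C$ points.

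A point $x$ within $cn$ of a non-primitive point satisfies $d(S^mx,x+b)\le2cn$ for some $b\in G$ and some $m\in[n/3,n/2]$. Since $J+m$ is disjoint from $J$ modulo $n$, two such points with the same $m$, $b$ and restriction are within $4cn+C$ of each other. By \eqref{eq:ball}, for small $c$ this excludes fewer than half of the extensions of each restriction. So (1) holds.
\end{proof}

We use Hall's marriage theorem for finite bipartite graphs. In particular, if all left vertices have degree at least $m\geq 1$ and all right vertices have degree at most $m$, then the left side can be matched. We also use the Mendelsohn--Dulmage theorem \cite{MD}: if one matching covers a set of left vertices and another covers a set of right vertices, then their union contains a matching which covers both sets. When an abelian group acts on the graph and all vertices have the same stabilizer, we apply these results to the orbits and obtain equivariant matchings.

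\section{Matching the periodic orbits}

In this section $S$ and $T$ are hyperbolic automorphisms in $SL_2(\Z)$ of tori $X$ and $Y$. We assume that $\tr S=\tr T$ and that their groups of fixed points are isomorphic, and we identify both groups with $G$. Conjugacies and embeddings are $\Gamma$-equivariant.

\begin{thm}\label{thm:dyn}
There is an equivariant bijection $h:\Per X\to\Per Y$ such that the following statements hold, and also hold with $X,Y,h$ replaced by $Y,X,h^{-1}$.
\begin{enumerate}
\item For each $\rho$ there is $\rho'$ with $\nu_{\rho'}(x)\le\nu_\rho(hx)$ for all $x$.
\item For $f\in C(Y)$ and $\e,\rho>0$ there is $f'\in C(X)$ such that $\{x:|f(hx)-f'(x)|>\e\}$ is $\rho$-small.
\end{enumerate}
\end{thm}

We obtain $h$ as a limit of conjugacies between larger and larger basic sets.

\subsection{Extending conjugacies}

Fix a $G$-invariant locally constant \emph{cost} $\omega:\tX\times\tY\to\{0,1\}$ and $G$-invariant clopen sets $V_X\subset\tX$ and $V_Y\subset\tY$. An invariant subshift of $\tX\times\tY$ is \emph{$(\delta,V_X)$-tight} if there is $R$ such that, for each of its points $(x,y)$ and each finite interval $I$, the total cost over $I$ is at most $\delta$ times the number of visits of $x$ to $V_X$ within time $R$ of $I$. We define \emph{$(\delta,V_Y)$-tight} similarly, and \emph{$\delta$-tight} by counting both kinds of visits.

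An invariant subshift of a product of basic sets is a \emph{graph} if both projections are injective on it. High Markov approximations of a graph are graphs. Cutting $I$ into pieces of length $R$ shows that they inherit each kind of tightness, with $3\delta$ in place of $\delta$.

When we speak of the \emph{number of visits} of a periodic point, we count over one period. With this convention the points with fewer than $M$ visits to $V_X$ form a closed set.

\begin{lem}\label{lem:extend}
Let $X'\subset X$ and $Y^\sharp\subset Y$ be basic sets. Let $\vartheta:\Per X'\to Y^\sharp$ be an equivariant injection with $\omega[x,\vartheta x]\le\delta V_X[x]$. Then the following holds for all large $M$. Let $X_c\subset X'$ be a subsystem of finite type containing all points of $X'$ with fewer than $M$ visits to $V_X$. Let $f:X_c\to Y^\sharp$ be an embedding with $(\delta,V_X)$-tight graph. Then $f$ extends to an embedding $e$ of $X'$ into a basic set, such that the graph of $e$ is $(3\delta,V_X)$-tight and $e(X'\setminus X_c)\cap Y^\sharp=\emptyset$.
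\end{lem}
\begin{proof}
\emph{Marks.} Choose a periodic point outside $Y^\sharp$ and four points $q_1,\dots,q_4$ homoclinic to it, with distinct free orbits. The subsystem $Q$ which they generate is proper and disjoint from $Y^\sharp$. Let $Y^\natural\supset Y^\sharp\cup Q$ be a basic set. Fix $k$ such that $Y^\natural$ is determined by its words of length $k$, and $Q$ and $Y^\sharp$ share no word of length $k$. Fix $\gamma$ such that any two $Y^\natural$-words can be joined by a word of length $\gamma$.

A \emph{mark} of type $j$ is a $G$-translate of $q_j[-\ell,\ell]$. We take $\ell\geq k$ so large that two marks which overlap with offset at most $k+\gamma$ are equal and have offset zero. To \emph{write} a mark is to overwrite a window of length $2\ell+2\gamma+1$ by the mark and two joining words. A sequence made of $Y^\sharp$-words of length at least $k$, separated by such windows, lies in $Y^\natural$. The only marks occurring in it are the written ones, because a mark contains no $Y^\sharp$-word of length $k$.

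\emph{Blocks.} For each $X'$-word $u$ of length $n$ choose $x_u\in X'\cap X_{n+\gamma',0}$ beginning with $u$, where $\gamma'$ is a constant. Put $y_u=\vartheta(x_u)[0,n)$. Join $u$ to each pair $(t,y)$, where $t\in[n/3,2n/3]$ and $y$ is obtained from $y_u$ by erasing the window centered at $t$ and $\ell+\gamma+1$ symbols at each end. Since $\vartheta$ is injective, the number of neighbours of a pair is bounded independently of $n$. So there is $L$ such that, for $n\ge L$, Hall's theorem assigns to each $u$ a position $t$ for which $(t,y)$ determines $u$. In the same way, for each $R$ there is $L_R$ such that for $n\ge L_R$ we can make $(t,y)$ encode $u$ together with $R$ further symbols on each side.

\emph{Cuts.} Let $M\ge L$, and let $X_c$ and $f$ be given. Take $R$ much larger than $\ell+\gamma$, the memory of $X_c$, the windows of $f$ and $f^{-1}$, and the radius in the tightness of $f$. Let $E$ be the set of $x\in X'$ for which $x[-R,R]$ is not an $X_c$-word. For each $x\in E$ there is an interval $J\ni0$ containing at least $M$ visits to $V_X$, such that the points $S^ix$, $i\in J$, are distinct modulo $G$. The same holds on a $G$-invariant clopen neighbourhood $B\subset E$ of $x$, with the sets $S^iB$, $i\in J$, disjoint. Cover $E$ by finitely many such $B$. From each in turn, remove the points whose $J$-segment meets a tower already constructed.

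This gives disjoint clopen towers, each passage through which contains at least $M$ visits to $V_X$. The times at which a trajectory enters a tower are its \emph{cuts}. They are at least $M$ apart, and every visit to $E$ is within bounded time of a cut. A point has no cuts exactly when it lies in $X_c$.

\emph{The code.} Let $L_*$ be much larger than $M$, $R$, $L_R$ and this bound. An interval between consecutive cuts is a \emph{free block} if its length is at most $3L_*$. A longer or half-infinite interval is divided into a free block of length $L_*$ at each finite end and a remaining \emph{core stretch}. On a $2R$-neighbourhood of a core stretch, $x$ agrees with a point of $X_c$.

To define $e(x)$, apply $f$ on the core stretches and replace each free block $u$ by $y_u$. Write a mark of type $4$ in each free block at its assigned position, using the longer encoding whenever $n\ge L_R$. At each junction write a mark of type $1$, $2$ or $3$, recording which of the two sides are free. If there are no cuts, put $e(x)=f(x)$. The map $e$ is continuous and equivariant, and $e(x)$ contains a mark if $x\notin X_c$. The marks reveal the decomposition, and the free blocks can then be decoded. A core stretch is recovered by $f^{-1}$ except for $R$ symbols at each end, and these are stored in the adjacent free blocks. So $e$ is injective.

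The cost of a free block is at most $\delta$ times its number of visits, plus a constant $C_1$ independent of $M$ and $f$. On a core stretch we have the tightness estimate for $f$, with an error of at most $C_1$ at each end. These estimates use each visit at most twice. Each cut is responsible for at most four errors $C_1$, and the visits in its tower pay for them once $\delta M\ge4C_1$.
\end{proof}

\begin{prop}\label{prop:glue}
Let $X'\subset X^\sharp$ and $Y'\subset Y^\sharp$ be basic sets, where $X'$ and $Y'$ contain all points of period one. Let $\vartheta_X:\Per X'\to Y^\sharp$ and $\vartheta_Y:\Per Y'\to X^\sharp$ be equivariant injections with
$$\omega[x,\vartheta_Xx]\le\delta V_X[x],\qquad\omega[\vartheta_Yy,y]\le\delta V_Y[y].$$
Then the following holds for all large $M$. Suppose that $\cG\subset X^\sharp\times Y^\sharp$ is a graph which is both $(\delta,V_X)$-tight and $(\delta,V_Y)$-tight, and whose projections contain all points of $X'$ and of $Y'$ with fewer than $M$ visits. Then there is a conjugacy between basic sets containing $X'$ and $Y'$ whose graph is $27\delta$-tight.
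\end{prop}
\begin{proof}
A high Markov approximation of $\cG$ is the graph of a conjugacy $f:X_c\to Y_c$ between subsystems of finite type of $X^\sharp$ and $Y^\sharp$. By Lemma \ref{lem:extend}, extend $f$ from $X_c\cap X'$ to an embedding $e$ of $X'$, and extend $f^{-1}$ from $Y_c\cap Y'$ to an embedding $e'$ of $Y'$. If $y=e(x)$ lies in $Y'$, then $x\in X_c$ and $y=f(x)$, so $e'(y)=x$. The symmetric statement holds too. Hence the pairs $(x,e(x))$ and $(e'(y),y)$ together form a graph, which is $9\delta$-tight. It is the union of two mixing subshifts with the common point $(0,f(0))$. Its high Markov approximations are therefore mixing, and any of them is the required graph.
\end{proof}

\begin{cor}\label{cor:start}
Any two proper subsystems of $X$ and $Y$ are contained in conjugate basic sets.
\end{cor}
\begin{proof}
Enlarge them to basic sets $X'$ and $Y'$ containing the points of period one. Take $\omega=0$, $V_X=\tX$ and $V_Y=\tY$. By \eqref{eq:many}, some basic set $Y^\sharp\supset Y'$ has at least as many primitive points as $X'$ for all large $n$ and all $a$. After enlarging it, this holds for all $n$. This gives $\vartheta_X$, and $\vartheta_Y$ is obtained in the same way. The Mendelsohn--Dulmage theorem provides a finite graph $\cG$ covering the points of period less than $M$.
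\end{proof}

\subsection{Improving a conjugacy}

The next proposition says that a conjugacy between large basic sets can be replaced by a nearby one between arbitrarily large basic sets. It is important that the map $p$ is fixed before $X'$ and $Y'$.

\begin{prop}\label{prop:improve}
Let $u:Y\to[0,1]$ be a $G$-invariant Lipschitz function equal to $1$ on a nonempty open set, and let $\delta,\rho>0$. There are proper subsystems $X_*$ and $Y_*$ with the following property. For each conjugacy $g:X_0\to Y_0$ between basic sets containing them, there is a continuous equivariant $p:\tX\to Y_0$ with $u\circ p\ne0$ such that any proper subsystems $X',Y'$ are contained in basic sets admitting a conjugacy $g'$ as follows. If $x\in X_{n,a}$ and $y=g'x$, then
\begin{enumerate}
\item $d(px,y)\le\delta u[y]$;
\item $d(x,x_0)+d(y,gx_0)\le\nu_\rho(x)+\delta u[y]$ for some $x_0\in X_0\cap X_{n,a}$.
\end{enumerate}
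\end{prop}
\begin{proof}
We may assume that $\delta$ is small in terms of $u$, and it suffices to get the estimates with $C\delta$ in place of $\delta$.

\emph{Step 1: the constants.} Choose a nonempty $G$-invariant clopen set $V\subset\tY$ on which $u=1$. Choose a basic set $Z_-$ which meets $V$ and contains every sequence that never visits $V$. Choose a $G$-invariant Lipschitz function $v$ on $Y$ with $0\le v\circ\pi\le1_V$, which vanishes near $Z_-$ and equals $1$ near some periodic point $y_*$. Constants depending only on these data and on $S,T$ are written $C_v$.

We now choose, in this order, a small $\delta_1$, a small $c_0$, the constant $c$ of Lemma \ref{lem:isop} for $\delta_1c_0$, a small $\e$, a large integer $K$, and a large $n_0$. Each depends only on what precedes it, in the way required below.

\emph{Step 2: two retractions onto $Y_0$.} Lemma \ref{lem:push} gives $U\subset\tY$ and $s:\tY\to Y_1$ with $U[y]\le\e v[y]$. We enlarge $Y_1$ to contain $y_*$. Since $K$ is chosen after $Y_1$, there is $\ell\le C_vK$ with the following property. By copying a piece of the trajectory of $y_*$, a point of $Y_1$ can be \emph{rewritten} inside $Y_1$ on any interval of length $\ell$, so that the new symbols force $v=1$ at $K$ times in that interval. Rewritings at least $\ell$ apart do not interfere.

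For $W=X,Y$, apply Lemma \ref{lem:push} again to get $U_W\subset\tW$ and $s_W$. We arrange that visits to $U_W$ are at least $3\ell$ apart and that
\begin{equation}\label{eq:UW}
\ell\,U_W[w]\le\e\nu_\rho(w),\qquad\ell\,U_Y[y]\le\e v[y].
\end{equation}
Let $W_*$ consist of the range of $s_W$ and the points of period at most $n_0$, together with $Y_1\cup Z_-$ if $W=Y$.

Now let $g$ be given. Apply Lemma \ref{lem:switch} to the identity of $\tW$, using $U_W$ and the smallest admissible set $E$. This gives a retraction $r_W:\tW\to W_0$. Let $D_W$ be the set of points of $U_W$ which visit $E$ within time $R$. By compactness, for large $R$ a point visits $D_W$ if and only if it is not in $W_0$. Put $\xi_X=gr_X$ and $\xi_Y=r_Y$. Apply Lemma \ref{lem:switch} to $\xi_W$, using $U$ and $s$. This time let $E$ consist of the points which visit $D_W$ within time $\ell+2k$, where $Y_0$ is determined by its words of length $2k+1$. Near each visit to $D_W$ the resulting sequence is a $Y_1$-word, and we rewrite it on the interval of length $\ell$ starting at that visit.

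We obtain continuous equivariant maps $p_W:\tW\to Y_0$, with $p_X=g$ on $X_0$ and $p_Y=\mathrm{id}$ on $Y_0$. Put $p=p_X$. Its range contains $Z_-$, so $u\circ p\neq0$. Call $p_Ww$ the \emph{skeleton} of $w$, and for periodic $w$ call $v[p_Ww]$ its \emph{level}. By construction,
\begin{equation}\label{eq:skel}
\begin{gathered}
KD_W[w]\le v[p_Ww],\qquad d(w,r_Ww)\le CD_W[w],\\
d(\xi_Ww,p_Ww)\le C\bigl(U[\xi_Ww]+\ell D_W[w]\bigr).
\end{gathered}
\end{equation}
In particular a point of level less than $K$ lies in $W_0$. As $v$ is Lipschitz, \eqref{eq:UW} and \eqref{eq:skel} give
\begin{equation}\label{eq:near}
U[\xi_Ww]\le C_v\e v[p_Ww],\qquad d(y,p_Yy)\le C_v\e v[y].
\end{equation}

A point $w\in W_{n,a}$ is determined by its skeleton, its times of visit to $D_W$, the symbols lost in rewriting, the choice of $\xi_Ww$ in a ball of radius $CU[\xi_Ww]$, and the choice of $w$ in a ball of radius $CD_W[w]$. By \eqref{eq:ball}, the number of $w$ with a given skeleton $z$ is therefore at most
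\begin{equation}\label{eq:fibre}
e^{cn/4}\ \text{ in all cases},\qquad e^{C_vk}(n/k)^{C_v(\e+1/K)k}\ \text{ if }v[z]\le k\le n.
\end{equation}
For the first bound we used that $U[\xi_Ww]$ and $\ell D_W[w]$ are at most $\e n$.

\emph{Step 3: Hall's condition.} Say that $x\in X_{n,a}$ and $y\in Y_{n,a}$ are \emph{related} if the distance between their skeletons is at most $\delta$ times the smaller of their levels. Let $W^*$ be the torus other than $W$. For a set $F$ of primitive points of $W_{n,a}$, let $N(F)$ be the set of primitive points of $W^*_{n,a}$ related to a point of $F$. We claim that for $n>n_0$,
\begin{equation}\label{eq:hall}
\parbox{0.85\textwidth}{either $N(F)$ contains at least $|F|$ points of $W_0^*$, or it contains all but at most $e^{-cn/2}N_n$ of the primitive points of $W^*_{n,a}$.}
\end{equation}

The points of level less than $K$ are matched by $g^{\pm1}$ with points of the same level. Divide the other points of $F$ into the sets $F_k$ of level in $[k,k+1)$, for integers $K\le k<c_0n$, and the remainder $F_\infty$. We will find $2^{k+1}|F_k|$ primitive points of $Y_0$, of level at least $K$, which are skeletons of points related to $F_k$. For $F_\infty$ we will find $2|F_\infty|$ such points, unless the second alternative holds. Since $\sum_{k\geq1}2^{-k-1}=1/2$, this proves \eqref{eq:hall}.

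Let $z$ be the skeleton of a point of $F_k$. Choose an arc $J\subset\Z/n$ of length $\lfloor n/3\rfloor$ on which the sum of $v$ along $z$ is largest. Divide $J$ into slots of a large length $\ell_v$, which depends only on $v$. As $c_0$ is small, at least $n/(8\ell_v)$ slots have $v$-sum at most $1/10$. Choose $j=\lceil\delta_1k\rceil\le2\delta_1k$ of these. At the center $t$ of each chosen slot, add to $z$ the point $\sum_{i\in\Z}T^{-t+in}\zeta_t$. Here $\zeta_t$ is taken from a fixed finite set of homoclinic points, so that $T^tz+\zeta_t$ is very close to $y_*$. Call the result $z'$, and put $z''=p_Yz'$.

If $\ell_v$ is large, then $v(T^tz')=1$ at each chosen center, and outside the chosen slots the values of $v$ change by at most $j/100$ in total. Passing from $z'$ to $z''$ changes them by at most $j/10$ in total, by \eqref{eq:near}. It follows that $v[z]<v[z'']\le3k$. It also follows that the $v$-sum of $z''$ on $J$ is strictly larger than on any disjoint arc of the same length. So $z''$ is primitive, since otherwise a shift by some $m\in[n/3,n/2]$ would preserve these sums. Moreover $d(z,z'')\le C_v\delta_1k\le\delta k$.

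There are at least $e^{-C_vk}(n/k)^{\delta_1k}$ choices of slots. The centers are among the at most $2k$ times at which $v(T^tz')=1$, so each $z'$ arises in at most $e^{C_vk}$ ways. Apply \eqref{eq:fibre} to the passage from $F_k$ to $z$ and to the passage from $z'$ to $z''$. The number of points $z''$ is then at least
$$|F_k|\,e^{-C_vk}(n/k)^{(\delta_1-C_v(\e+1/K))k}\ge|F_k|\,e^{-C_vk}c_0^{-\delta_1k/2}\ge2^{k+1}|F_k|.$$

If $F_\infty$ is nonempty, apply Lemma \ref{lem:isop} to $p_W(F_\infty)$. A point within $2\delta_1c_0n$ of this set has $v$-sum at least $c_0n/2\ge K$, and any point having it as skeleton is related to $F_\infty$. In case (1) of the lemma, apply $p_Y$ to the points obtained. Their images are primitive by \eqref{eq:near}, and by \eqref{eq:fibre} they number at least $e^{cn/2}|F_\infty|\ge2|F_\infty|$. In case (2), the first bound in \eqref{eq:fibre} gives the second alternative. This proves \eqref{eq:hall}.

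Hall's condition $|N(F)|\ge|F|$ follows. Indeed, suppose it fails for $F$. The two sides have equally many primitive points, so it also fails for the complement $F'$ of $N(F)$. Both sets then satisfy the second alternative, so both have at most $e^{-cn/2}N_n$ elements. But $|F|+|F'|$ exceeds the number of primitive points, which is at least $N_n/2$. For $n\le n_0$, the map $g$ itself is a matching of related points.

Now let $X'$ and $Y'$ be given. We may assume that they are basic sets containing $X_0$ and $Y_0$. By \eqref{eq:many}, there is a basic set $Y^\sharp\supset Y'$ whose number of primitive points in $Y_{n,a}$ exceeds $|X'\cap X_{n,a}|+e^{-cn/2}N_n$ for all large $n$. For these $n$ and for $F\subset X'$, either alternative in \eqref{eq:hall} gives $|N(F)\cap Y^\sharp|\ge|F|$. We enlarge $Y^\sharp$ to contain all points of the finitely many remaining periods. Hall's theorem now gives an equivariant injection $\vartheta_X:\Per X'\to Y^\sharp$ made of related pairs. Similarly we get $X^\sharp\supset X'$ and $\vartheta_Y$.

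Put $V_W=p_W^{-1}(V)$. Let $\omega(x,y)=1$ if the cells $(p_Xx)_0$ and $(p_Yy)_0$ are far, and $0$ otherwise. Related pairs satisfy
\begin{equation}\label{eq:rel}
\omega[x,y]\le C\delta\min(V_X[x],V_Y[y]).
\end{equation}

\emph{Step 4: points with few visits.} We fix an arbitrary $M$ and construct the graph $\cG$ needed in Proposition \ref{prop:glue}.

Choose $k_-$ such that $Z_-$ is determined by its words of length $2k_-+1$. A time $i$ is an \emph{anchor} of $z\in Y_0$ if $z[i-k_-,i+k_-]$ is not a $Z_-$-word. We take $k_-$ so large that every time at which $v>0$ is an anchor. By compactness, every anchor is within bounded time of a visit to $V$. So there is $M'$ such that fewer than $M$ visits to $V$ imply fewer than $M'$ anchors, either in total or per period. Choose $\ell_-$ such that any two $Z_-$-words can be joined inside $Z_-$ by a word of length $\ell_-$ which forces a visit to $V$. This depends only on Step 1, so we may assume that $\ell_-\le\delta K$.

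Let $R_0$ exceed $\ell$, $k_-$, the memories of $X'$, $Y'$ and $Y_0$, and the windows of $V$, $g^{\pm1}$, $p_X$ and $p_Y$. By compactness, we may also assume that a point of $W'\in\{X',Y'\}$ agrees with the point of $W_0$ having the same skeleton, except within time $R_0$ of its visits to $D_W$. Let $L_0>30R_0$; it will be fixed shortly.

A \emph{cluster} of $z$ is a maximal set of anchors with gaps less than $L_0$. If its first and last anchors are $t_1$ and $t_2$, its \emph{body} is the word $z[t_1-10R_0,t_2+10R_0]$. A \emph{$W$-decoration} of the body is a word $w[t_1-3R_0,t_2+3R_0]$, where $w\in W'$ and the skeleton of $w$ has a cluster with this body in this place. Each visit to $D_W$ is followed within time $\ell$ by $K$ anchors which are visits to $V$. The choice of $R_0$ therefore has three consequences.
\begin{itemize}
\item If all clusters of $z$ are finite, the points of $W'$ with skeleton $z$ correspond to arbitrary choices of one decoration for each cluster.
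\item A cluster has exactly one $W$-decoration unless it is \emph{active}, meaning that at least $K$ of its anchors are visits to $V$.
\item A cluster with at most $M'$ anchors has at least one and at most $K_1$ decorations, where $K_1$ does not depend on $L_0$.
\end{itemize}

Directly after the body of each active cluster, lay out $m$ \emph{slots} of length $\ell_-$, with \emph{separators} of length $2k_-+1$ before, between and after them. Take $L_0$ larger than their total length plus $30R_0$. A \emph{filling} of a slot is a word which joins the adjacent separators inside $Z_-$. Changing fillings keeps $z$ in $Y_0$ and changes no anchor, body or separator. Each slot has at most $b$ fillings, for a constant $b$, and we distinguish one which forces a visit to $V$.

Fix the separators and an active body with at most $M'$ anchors. A \emph{$W$-state} is a $W$-decoration together with a filling of each slot. It is \emph{poor} if fewer than $M$ fillings are distinguished. Join a poor state to each state of the other side which arises by making one more filling distinguished and choosing any decoration. A poor state has at least $m-M$ such neighbours, and each state arises in this way at most $K_1bM$ times. Take $m=M+K_1bM$. The theorems of Hall and Mendelsohn--Dulmage give a partial bijection between $X$-states and $Y$-states which covers the poor states of both sides and changes exactly one filling.

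Let $\cG_1\subset X'\times Y'$ consist of the pairs with the following properties. Their skeletons have the same anchors, and every cluster has at most $M'$ anchors. The skeletons agree outside the slots. The states at each active cluster are matched. Then $\cG_1$ is a graph. Each active cluster costs at most $\ell_-\le\delta K$, so $\cG_1$ is $(\delta,V_X)$-tight and $(\delta,V_Y)$-tight. Its projections contain all points of $X'$ and $Y'$ with fewer than $M$ visits, except possibly those which have period at most $M'L_0$ and at least one visit. Indeed, a longer period forces a gap of length $L_0$ between anchors in every period.

The exceptional points are finitely many. They are isolated among the points with fewer than $M$ visits, because a nearby point either has many visits or has bounded period. Let $\beta\subset X^\sharp\times Y^\sharp$ be an equivariant matching of related periodic points which covers $\Per X'$ and $\Per Y'$. It is obtained from $\vartheta_X$ and $\vartheta_Y$ by the Mendelsohn--Dulmage theorem. On periodic points with no visits, both $\beta$ and $\cG_1$ agree with $g$, since these points have level zero.

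Use $\beta$ on the points of period at most $M'L_0$, and $\cG_1$ on all other points. Keep only the pairs $(x,y)$ in which $x\in X'$ has fewer than $M$ visits or $y\in Y'$ has fewer than $M$ visits. By the previous paragraph the resulting set $\cG$ is closed, so it is a graph. By \eqref{eq:rel} it is $(C\delta,V_X)$-tight and $(C\delta,V_Y)$-tight.

\emph{Step 5: conclusion.} Proposition \ref{prop:glue} gives a conjugacy $g'$ whose graph is $C\delta$-tight. For its periodic pairs,
$$d(p_Xx,p_Yy)\le C\delta\bigl(u[p_Xx]+u[p_Yy]\bigr).$$
Since $u$ is Lipschitz and $\delta$ is small, this and \eqref{eq:near} give $d(px,y)\le C\delta u[y]$ and $u[px]\le2u[y]$. For (2), take $x_0=r_Xx$ and use \eqref{eq:UW}, \eqref{eq:skel} and \eqref{eq:near}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dyn}}

Choose Lipschitz functions $f_k$, $k\ge2$, on $Y$ for even $k$ and on $X$ for odd $k$, such that every member of a dense set of functions on either torus occurs infinitely often. We construct conjugacies $g_k$ between basic sets. We describe an even stage $k$; at odd stages the two tori exchange roles.

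Choose $\rho_k\le1/k$ so small that $\nu_{\rho_k}$ vanishes on all points of period at most $k$ in both tori. A further condition on $\rho_k$ is imposed below. Choose $u_k$ on $Y$ as in Proposition \ref{prop:improve}, with $6k\,u_k[\,\cdot\,]\le\nu_{\rho_k}$. Choose $\delta_k\le1$ smaller than the reciprocals of the Lipschitz constants of $u_k$ and $f_k$. The proposition gives subsystems $X_*$ and $Y_*$. Only now do we choose $g_k$, with domain and range containing these subsystems and all points of period at most $k$. For $k=2$ we use Corollary \ref{cor:start}. For $k>2$ we use the last part of Proposition \ref{prop:improve} at stage $k-1$.

The proposition, applied to $g_k$, gives a map $p_k$. Points with a unique preimage are dense in $\tX$, so there is a nonzero Lipschitz function $\phi_k\ge0$ on $X$ with $\phi_k\circ\pi\le u_k\circ p_k$. By \eqref{eq:thin}, there is a Lipschitz function $f_k'$ on $X$ such that
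$$e_k(x,y)=\bigl(|f_k'(x)-f_k(y)|-1/k\bigr)_+$$
satisfies $e_k[x,p_kx]\le\phi_k[x]$. Whatever $g_{k+1}$ is chosen at the next stage, part (1) of the proposition gives $u_k[p_kx]\le2u_k[y]$ for its periodic pairs $(x,y)$. Hence
\begin{equation}\label{eq:inv}
\phi_k[x]+e_k[x,y]\le5u_k[y].
\end{equation}

By part (2), at any later stage $m$ each periodic pair of $g_{m+1}$ is within $\nu_{\rho_m}(x)+\nu_{\rho_m}(y)$ of a pair of $g_m$. For small $\rho_m$, this distance is at most an arbitrarily small multiple of $\phi_k[x]+u_k[y]$. All functions in \eqref{eq:inv} are Lipschitz. We can therefore choose $\rho_m$ so that, for every $k<m$, the constant in \eqref{eq:inv} increases by at most $2^{-m}$ on passing from $g_m$ to $g_{m+1}$.

Part (2) also shows that $g_{m+1}=g_m$ on points of period at most $m$. So the maps $g_m$ stabilize to an equivariant bijection $h:\Per X\to\Per Y$. For even $k$ it satisfies
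$$\phi_k[x]+e_k[x,hx]\le6u_k[hx]\le\nu_{\rho_k}(hx)/k.$$
The first term gives statement (1), and the odd stages give its counterpart. The second term shows that $h$ maps the set where $|f_k'-f_k\circ h|>2/k$ to a $\rho_k$-small set. With the counterpart of (1), this gives (2). The odd stages give the counterpart of (2). \qed

\section{Completions and a lifting theorem}

Put $\cD_X=C(X/G)\rtimes\Z$. Since $S-I$ identifies $X/G$ with $X$, this is isomorphic to $C(X)\rtimes_S\Z$. In this section all functions on $X$ and all subsets of $X$ are $G$-invariant. A \emph{corner over $X$} is an algebra $PM_k(\cD_X)P$, where $P\in M_k(C(X/G))$ is a nonzero projection. It is unital, separable and nuclear, and satisfies the UCT.

\subsection{Cuntz comparison}

We write $\precsim$ for Cuntz subequivalence. The action on $X/G$ is topologically free, so every nonzero positive element of $\cD_X\otimes\mathcal K$ dominates a nonzero function. By \cite{HW}, $\cD_X$ has finite nuclear dimension, say $n$. By \cite[Theorem 1 and Lemma 1]{Rob} we therefore have
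\begin{equation}\label{eq:comp}
a\precsim c_0\oplus\dots\oplus c_n\quad\text{if }d_\tau(a)\le\tfrac12d_\tau(c_i)\text{ for all $i$ and all $\tau$},
\end{equation}
where $\tau$ runs over the lower semicontinuous $2$-quasitraces with values in $[0,\infty]$.

\begin{lem}\label{lem:small}
For each nonzero positive $b$ there is $\rho$ such that $f\precsim b$ for every continuous $f\ge0$ for which $\{f>0\}$ is $\rho$-small.
\end{lem}
\begin{proof}
The element $b$ dominates $n+1$ orthogonal nonzero Lipschitz functions with values in $[0,1]$. Let $v$ be one of them. By \eqref{eq:comp}, it suffices to find $\rho$ such that $\mu(F)\le\frac12\int v\,d\mu$ for every invariant Borel measure $\mu$, possibly infinite, and every compact subset $F$ of a $\rho$-small open set.

Let $Z$ be a basic set containing all points along whose trajectory $v$ vanishes. Choose a nonzero Lipschitz function $v_0$ with $0\le v_0\le v$ which vanishes on $Z$. Choose $\rho$ with $20\nu_\rho\le v_0[\,\cdot\,]$. Given $F$, there is a Lipschitz $\phi\ge1_F$ with $20\phi[\,\cdot\,]\le v_0[\,\cdot\,]$. It vanishes on $Z$, since periodic points are dense in $Z$. By \eqref{eq:close}, along any trajectory $20\sum_I\phi\le\sum_Iv+C'$ for all intervals $I$, where $C'$ is independent of $I$.

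We claim that each $x\in F$ has an interval $I\ni0$ with $10\sum_I\phi<\sum_Iv$. Otherwise the sums of $v$ and $\phi$ along the whole trajectory are finite, and $x$ is asymptotic to $Z$ in both directions. Close up long segments of the trajectory through $Z$. The sums of $\phi$ and $v_0$ along the resulting periodic points converge to those along $x$. Thus $20\le20\sum\phi\le\sum v\le10\sum\phi<\infty$, which is absurd.

By compactness these intervals can be taken of length at most some $L$. Any finite family of intervals has a subfamily with the same union and multiplicity at most two. So the number of visits to $F$ in an interval $I$ is at most $\frac15$ times the sum of $v$ over the $L$-neighbourhood of $I$. Integrate, and let the length of $I$ tend to infinity.
\end{proof}

\begin{lem}\label{lem:cancel}
For each nonzero positive $b$ there is a nonzero positive $b'$ such that $b'\precsim c_0\oplus\dots\oplus c_n$ whenever $b\precsim c_i\oplus b'$ for all $i$.
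\end{lem}
\begin{proof}
Choose a function $f\ge0$ of norm one with $f\oplus f\oplus f\precsim b$, and put $b'=(f-\frac12)_+$. Suppose that $b\precsim c\oplus b'$. We first show that $(f-\frac14)_+$ lies in the ideal generated by $c$.

Consider an irreducible representation which annihilates $c$. In its image we have $f\oplus f\oplus f\precsim b'$. If it is finite-dimensional, it annihilates $f$, by counting ranks. Otherwise it has the same kernel as the representation on $\ell^2(\Z)$ attached to some trajectory \cite{Wil}. There is then a band operator $z$ with $\|z^*b'z-f\oplus f\oplus f\|<\frac14$. Counting ranks, the number of times at which $f>\frac14$ in an interval at least triples when the interval is enlarged by the band width. This number grows at most linearly, so it is zero, as required.

It follows that $b'$ is dominated by a finite multiple of $c$. If $d_\tau(c)<\infty$, we may therefore cancel in $3d_\tau(b')\le d_\tau(c)+d_\tau(b')$. So $d_\tau(b')\le\frac12d_\tau(c)$ for all $\tau$, and \eqref{eq:comp} applies.
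\end{proof}

\subsection{The completion}

Choose nonzero functions $b_k\ge0$ such that $\{b_k>0\}$ is $1/k$-small and $b_{k+1}\oplus b_{k+1}\precsim b_k$. By Lemma \ref{lem:small} this is possible, and every nonzero positive element dominates some $b_k$. For a corner $\cB$ put
$$\mathcal N_k=\{x\in\cB:\|x-x'\|<2^{-k}\text{ for some }x'\in\cB\text{ with }x'^*x'\precsim b_k\}.$$
These sets are self-adjoint and stable under multiplication by contractions, and $\mathcal N_{k+1}+\mathcal N_{k+1}\subset\mathcal N_k$. Their intersection is zero, because the finite-dimensional representations separate $\cB$ and each of them annihilates $b_k$ for large $k$. They define a metrizable topology, which we call the \emph{rank topology}.

In $\cB_\infty=\ell^\infty(\cB)/c_0(\cB)$, let $\cC(\cB)$ be the $C^*$-algebra of sequences which are Cauchy in this topology. Let $J(\cB)$ consist of those which tend to zero; it is an ideal of $\cB_\infty$. We get an extension
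$$0\longrightarrow J(\cB)\longrightarrow\cC(\cB)\stackrel{\Lim}{\longrightarrow}\overline\cB\longrightarrow0.$$
The algebra $\overline\cB$ contains $\cB$. A basic neighbourhood of zero in it consists of the limits of sequences in $\mathcal N_k$. By a diagonal argument, its unit ball is the completion of the unit ball of $\cB$. This construction commutes with passing to matrices and corners. We call $a\in\overline\cB_+$ \emph{large} if $b\precsim a$ in $\overline\cB$ for some nonzero $b\in\cB_+$.

\begin{lem}\label{lem:large}
If $x\in\cC(\cB)_+$ and $\Lim x$ is large, then $y\precsim x$ for all $y\in J(\cB)_+$.
\end{lem}
\begin{proof}
Replacing $x$ by a suitable $z^*xz$, we may assume that $\Lim x$ is an element of $\cB$ with infinite spectrum. Functional calculus gives orthogonal positive elements $x_0,\dots,x_n\precsim x$ whose limits $a_i$ are nonzero elements of $\cB$. Choose $\e>0$ and a nonzero $b$ dominated by every $(a_i-2\e)_+$. Let $b'$ be given by Lemma \ref{lem:cancel}. Write $x_i=(x_{i,m})_m$ and $y=(y_m)_m$. For large $m$ we have $b\precsim(x_{i,m}-\e)_+\oplus b'$ for all $i$. Thus for each $\e'>0$ and all large $m$,
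$$(y_m-\e')_+\precsim b'\precsim\bigoplus_i(x_{i,m}-\e)_+.$$
The cut-down by $\e$ allows uniformly bounded witnesses, so $y\precsim\sum_i x_i\precsim x$ in $\cB_\infty$. As $y$ lies in the ideal $J(\cB)$, the witnesses can be taken there.
\end{proof}

\subsection{Lifting homomorphisms}

For non-separable $E$, the group $KK(\cA,E)$ is the inductive limit over the separable subalgebras of $E$. When $\cA$ is nuclear, every extension gives a six-term exact sequence in the second variable. Two $*$-homomorphisms $\Phi,\Phi'$ which agree modulo an ideal $J$ have a difference class $[\Phi,\Phi']\in KK(\cA,J)$.

\begin{lem}\label{lem:lifts}
Let $\cA$ be separable, unital and nuclear. Let $\Lambda:\cA\to\overline\cB$ be a unital $*$-homomorphism which sends nonzero positive elements to large elements. By a \emph{lift} we mean a $*$-homomorphism $\Phi:\cA\to M_2(\cC(\cB))$ with $\Lim\Phi=\Lambda\oplus0$.
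\begin{enumerate}
\item If the boundary map sends $[\Lambda]$ to zero in $KK^1(\cA,J(\cB))$, then a lift exists.
\item For each lift $\Phi$ and each $\xi\in KK(\cA,J(\cB))$ there is a lift $\Phi'$ with $[\Phi',\Phi]=\xi$.
\item Lifts with $[\Phi,\Phi']=0$ are conjugate by a unitary in $1+M_2(J(\cB))$.
\end{enumerate}
\end{lem}
\begin{proof}
Pull back the extension along the unital map $\cA\oplus\C\to M_2(\overline\cB)$, $(a,t)\mapsto\Lambda(a)\oplus t1$. By Lemma \ref{lem:large}, every positive element outside the ideal dominates every positive element of the ideal. Adding countably many witnesses repeatedly, we find a separable unital subextension with the same property and the same quotient. We can make its ideal $J_0$ contain any given separable set. So we may assume that all the $KK$-data in the statement live in $J_0$.

Let $x$ be positive and not in $J_0$. The algebra $\overline{xJ_0x}$ is full in $J_0$. For a positive $y$ in it, choose a function $e$ of $y$ which acts as a unit on $(y-\e)_+$. Then $y\precsim(1-e)x(1-e)$, which verifies the stability criterion of \cite{HR}. Hence $J_0$ is stable and the extension is purely large; compare \cite{BG}. By the Elliott--Kucerovsky theorem \cite{EK} it absorbs every unital trivial extension. Consequently the extension of $\cA$ is absorbing, and so are all its splittings $\cA\to M(J_0)$.

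An absorbing extension with trivial class splits, which gives (1). If $\Phi$ is absorbing, every class in $KK(\cA,J_0)$ has the form $[\Phi',\Phi]$, which gives (2). For these facts on absorption see \cite[Section 5]{CGSTW}.

For (3), the stable uniqueness theorem of \cite{DE} gives a representation $\Theta$ such that $\Phi\oplus\Theta$ and $\Phi'\oplus\Theta$ are asymptotically conjugate by unitaries in $1+M_2(J_0)$. Szab\'o \cite{Sza} has shown that $\Theta$ can be removed. The approximate version which we need also has a direct proof. Fix a finite set $F\subset\cA$. Up to a small error on $F$, the map $\Phi$ is unitarily equivalent to $\Phi\oplus\Theta^\infty$. Under this equivalence the elements $\Phi'(a)-\Phi(a)$, $a\in F$, are almost supported on finitely many summands. Inserting one more copy of $\Theta$ beyond those summands gives a single unitary which approximately carries $\Phi\oplus\Theta$ to $\Phi$ and $\Phi'\oplus\Theta$ to $\Phi'$. So $\Phi$ and $\Phi'$ are approximately conjugate by unitaries in $1+J_0$. A diagonal argument gives exact conjugacy in $1+M_2(J(\cB))$.
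\end{proof}

If the two lifts in (3) are unital maps into $\cC(\cB)\oplus0$, then the unitary commutes with $1\oplus0$. They are then conjugate by a unitary in $1+J(\cB)$.

\begin{thm}\label{thm:lift}
Let $\cA$ and $\cB$ be corners over $X$ and $Y$. Let $\Lambda:\overline\cA\to\overline\cB$ be a $*$-isomorphism which is a homeomorphism on bounded sets for the rank topologies. Assume that:
\begin{enumerate}
\item $\Lambda$ sends nonzero elements of $\cA_+$ to large elements, and $\Lambda^{-1}$ does the same for $\cB_+$;
\item there is an invertible $\kappa\in KK(\cA,\cB)$ with $\kappa[1]=[1]$ whose image in $KK(\cA,\overline\cB)$ is $[\Lambda|_\cA]$;
\item there is $\chi\in KK(\cA,\C)$ with $\chi[1]=1$.
\end{enumerate}
Then $\cA\cong\cB$.
\end{thm}
\begin{proof}
Write $\cC=\cC(\cB)$ and $J=J(\cB)$. A map $r:\N\to\N$ tending to infinity induces an endomorphism $r^*$ of $\cC$ by reindexing. It preserves $J$, fixes $\cB$, and does not change limits.

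\emph{Step 1: a lift which is invariant under reindexing.} Let $j:q\cA\to\cA$ be Cuntz's $KK$-equivalence \cite{Cun}. We suppress tensor factors $\mathcal K$. Represent $\kappa\circ j$ by a $*$-homomorphism $j':q\cA\to\cB$. By (2) there is a homotopy $H$ from $\Lambda j$ to $j'$ in $\overline\cB$. Put
$$\mathcal P=\{(x,f,b)\in\cC\oplus C([0,1],\overline\cB)\oplus\cB:f(0)=\Lim x,\ f(1)=b\}.$$
The projection onto $\cB$ is split by $b\mapsto(b,b,b)$, and its kernel is the mapping cone of $\Lim$. Hence
$$KK(q\cA,\mathcal P)=KK(\cA,J)\oplus KK(\cA,\cB).$$
For a lift $\Phi$ of $\Lambda|_\cA$, let $o(\Phi)$ be the first component of the class of $(\Phi j,H,j')$. Then $o(\Phi')-o(\Phi)=[\Phi',\Phi]$, and $o(r^*\Phi)$ is the image of $o(\Phi)$ under $r^*$.

By (2) the boundary of $[\Lambda|_\cA]$ vanishes. So Lemma \ref{lem:lifts} gives a lift with $o(\Phi)=0$. It satisfies
\begin{equation}\label{eq:Phi}
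[r^*\Phi,\Phi]=0\ \text{ for all }r,\qquad[\Phi]=\kappa\ \text{ in }KK(\cA,\cC).
\end{equation}
The class $\eta=[\Phi(1),1\oplus0]\in K_0(J)$ is fixed by every $r^*$ and vanishes in $K_0(\cC)$. We may therefore change $\Phi$ by $-\eta\circ\chi$ without affecting \eqref{eq:Phi}. After this change the class $\eta$ is zero. By Lemma \ref{lem:lifts}(3), applied to $\C$, we may conjugate $\Phi$ to a unital map $\cA\to\cC$. Any two reindexings of $\Phi$ are then conjugate by a unitary in $1+J$.

\emph{Step 2: an embedding of $\cA$ into $\cB$.} We use the reindexing argument of \cite{Gab}, keeping track of the rank topology. Write $\Phi=(\varphi_m)_m$, and let $F_k$ be increasing finite sets with dense union in $\cA$. For each $k$ and all sufficiently large $m,m'$, there is a unitary in $1+\mathcal N_k$ which conjugates $\varphi_{m'}$ to within $2^{-k}$ of $\varphi_m$ on $F_k$. Otherwise two reindexings of $\Phi$ would not be conjugate in $1+J$.

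Choose $m_1<m_2<\cdots$ accordingly, and such unitaries $u_k$ for the pairs $m=m_k$, $m'=m_{k+1}$. The products $w_k=u_1\cdots u_k$ are Cauchy in the rank topology, and their limit is a unitary $w\in\overline\cB$. The maps $\Ad w_k\circ\varphi_{m_{k+1}}$ converge in norm to a unital $*$-homomorphism $\varphi:\cA\to\cB$. We have $\varphi=\Ad w\circ\Lambda|_\cA$, so $\varphi$ is injective. The map $K_*(\cB)\to K_*(\cB_\infty)$ is injective, so \eqref{eq:Phi} shows that $\varphi_*=\kappa_*$. By the UCT, $\varphi$ is a $KK$-equivalence.

\emph{Step 3: the isomorphism.} Identify $\cA$ with $\varphi(\cA)$, and $\overline\cA$ with $\overline\cB$ through $\Ad w\circ\Lambda$. Then $\cC(\cA)\subset\cC(\cB)$ and $J(\cA)\subset J(\cB)$. By (1), Lemma \ref{lem:lifts} applies to the inclusion $\cB\to\overline\cA$. Its boundary class vanishes on restriction to $\cA$, so it vanishes, and there is a lift $\Psi$. Restriction to $\cA$ is an isomorphism on $KK(\,\cdot\,,J(\cA))$. So by parts (2) and (3) of that lemma, we can arrange that $\Psi|_\cA$ is the inclusion as constant sequences. In particular $\Psi$ is a unital map $\cB\to\cC(\cA)$.

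Now $\Psi$ and the constant embedding $\cB\to\cC(\cB)$ are two lifts of $\cB\to\overline\cB$ which agree on $\cA$. Their difference class therefore vanishes, and they are conjugate by a unitary $u\in\cB_\infty$. This unitary commutes with $\cA$ and satisfies $u^*\cB u\subset\cA_\infty$. By Elliott's one-sided intertwining argument \cite[Proposition 2.3.5]{Ror}, the existence of such a unitary implies that $\cA\cong\cB$.
\end{proof}

\section{Isomorphisms for hyperbolic matrices}

Let $S$, $T$ and $h$ be as in Section 3. Let $W\subset\tX\times\tY$ be the closure of the graph of $h$, and put $\cE=C(W/G)\rtimes\Z$. The space $W$ is zero-dimensional, and $\cE$ contains both $\cD_X$ and $\cD_Y$.

\begin{prop}\label{prop:Lambda}
There is a $*$-isomorphism $\Lambda:\overline{\cD_X}\to\overline{\cD_Y}$ which is a homeomorphism on bounded sets and satisfies condition (1) of Theorem \ref{thm:lift}. Its restriction to $\cD_X$ and the inclusion of $\cD_Y$ extend to a single $*$-homomorphism $\cE\to\overline{\cD_Y}$.
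\end{prop}
\begin{proof}
Let $\cQ_Y$ be the $C^*$-algebra of bounded $G$-invariant functions on $\Per Y$ which, for all $\e$ and $\rho$, are within $\e$ of a continuous function outside a $\rho$-small set. The approximants can be taken $G$-invariant and uniformly bounded. By Lemma \ref{lem:small} they converge in the rank topology, to a limit which does not depend on their choice. This gives a $*$-homomorphism $\cQ_Y\rtimes\Z\to\overline{\cD_Y}$. By Theorem \ref{thm:dyn}, $h$ identifies $\cQ_X$ with $\cQ_Y$. By \eqref{eq:thin}, this algebra contains $C(W/G)$. We obtain the map on $\cE$, and we let $\Lambda$ be its restriction to $\cD_X$.

We check that $\Lambda$ is continuous. An element of $\mathcal N_m$ is within $2^{-m}$ of some $zb_mz'$. The element $\Lambda(b_m)$ is a limit of functions $f_i\ge0$ on $Y$. For each $\e>0$, the set $\{f_i>\e\}$ is contained, on periodic points, in the union of $h(\{b_m>0\})$ and a set which becomes arbitrarily small as $i\to\infty$. Let $k$ be given and let $m$ be large. By Theorem \ref{thm:dyn}(1) and Lemma \ref{lem:small}, for large $i$ the function $(f_i-\e)_+$ is dominated by the $k$-th function in the sequence chosen for $Y$. Taking $\e$ small in terms of $\|z\|\|z'\|$, we see that $\Lambda(\mathcal N_m)$ lies in the $k$-th basic neighbourhood of zero.

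So $\Lambda$ extends to the completions. The map constructed from $h^{-1}$ is its inverse, since both composites are continuous on bounded sets and fix the generators.

By symmetry, it remains to find, for a nonzero function $f\ge0$ on $X/G$, a nonzero $b\in(\cD_Y)_+$ with $\Lambda^{-1}(b)\precsim f$. Choose orthogonal nonzero functions $a_k\precsim b_{k+1}$, $k\ge0$, supported in $\{f>\|f\|/2\}$. Let $\rho_k$ be given by Lemma \ref{lem:small} for $a_k$. Take a function $t\ge0$ of norm one on $Y/G$ with sufficiently small support. Take continuous approximants $t_k$ of $t\circ h$ with $0\le t_k\le1$, and put
$$s_{-1}=0,\qquad s_k=\max_{j\le k}\,\bigl(t_j-\tfrac12+2^{-j-2}\bigr)_+.$$
The function $s_0$ vanishes unless $t_0>\frac14$. For $k\geq1$, the difference $s_k-s_{k-1}$ vanishes unless $t_k-t_{k-1}>2^{-k-2}$. So if the approximations are good enough, each set $\{s_k>s_{k-1}\}$ is $\rho_k$-small. There are then $z_k\in\cD_X$ with
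$$z_k^*z_k=(s_k-s_{k-1}-2^{-k-4})_+,\qquad z_kz_k^*\in\overline{a_k\cD_Xa_k}.$$
The $z_k$ have orthogonal ranges, so the partial sums of $\sum z_k$ are contractions. They converge in the rank topology to some $z$. We have $zz^*\precsim f$ and $z^*z\ge\Lambda^{-1}((t-\frac58)_+)$, as required.
\end{proof}

The Pimsner--Voiculescu sequence gives $K_0(\cD_X)=\Z[1]\oplus\Z\beta_X$, where $\beta_X$ is the Bott class of $X/G$, normalized to have rank zero.

\begin{prop}\label{prop:KK}
For either choice of sign, there is an invertible $\kappa\in KK(\cD_X,\cD_Y)$ with $\kappa[1]=[1]$ and $\kappa\beta_X=\pm\beta_Y$ whose image in $KK(\cD_X,\cE)$ is the class of the inclusion.
\end{prop}
\begin{proof}
Let $M_X=(X\times\R)/\Gamma$ be the mapping torus of $X/G$, and define $M_Y$ and $M_W$ likewise. The covering $X\times\R\to M_X$ is connected, so it gives a surjection $H_1(M_X)\to\Gamma$. Both groups have rank one and torsion of order $|G|$, so this is an isomorphism.

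The closed orientable $3$-manifold $M_X$ is parallelizable, so its top cell splits off stably. What remains is a $2$-complex with $H_1=\Gamma$ and $H_2=\Z$. For large $m$, the suspension $\Sigma^mM_X$ is therefore homotopy equivalent to the wedge of the Moore space $M(\Gamma,m+1)$ and the spheres $S^{m+2}$ and $S^{m+3}$. The same holds for $M_Y$. So there is a homotopy equivalence $\Sigma^mM_X\to\Sigma^mM_Y$ which induces the identity on $\Gamma$.

Since $M_W$ is one-dimensional, Hopf's classification theorem says that maps $\Sigma^mM_W\to\Sigma^mM_Y$ are classified by the \v Cech group $H^1(M_W;\Gamma)$. The direct map and the map through $\Sigma^mM_X$ both correspond to the covering $W\times\R\to M_W$. So they are homotopic. Splitting off a base point, we get a $KK$-equivalence between $C(M_X)$ and $C(M_Y)$ which is compatible with the maps to $C(M_W)$. Connes' Thom isomorphism \cite{FS} gives a natural odd $KK$-equivalence between a crossed product by $\Z$ and its mapping torus. We thus obtain an invertible $\kappa$ compatible with the inclusions into $\cE$.

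The Bott classes vanish in $K_0(\cE)$, because $W/G$ is zero-dimensional. Evaluating in a one-dimensional representation of $\cE$ shows that $\kappa[1]\in[1]+\Z\beta_Y$ and $\kappa\beta_X\in\Z\beta_Y$. We may add $\beta_Y\circ\chi$ to $\kappa$, for any $\chi\in KK(\cD_X,\C)$, without changing its image in $KK(\cD_X,\cE)$ or its action on $K_1$. By the UCT we can choose $\chi$ so as to obtain the required values on $K_0$, and the new class is still invertible.
\end{proof}

\begin{thm}\label{thm:hyp}
Let $S,T\in SL_2(\Z)$ be hyperbolic, with the same trace and isomorphic groups of fixed points. Let $P,P'\in M_k(C(\T^2))$ be projections of the same rank $q\geq1$, with Chern numbers $c$ and $\pm c$, where $c$ is prime to $q$. Then
$$PM_k(C(\T^2)\rtimes_S\Z)P\cong P'M_k(C(\T^2)\rtimes_T\Z)P'.$$
\end{thm}
\begin{proof}
Regard these algebras as corners $\cA$ and $\cB$ over $X$ and $Y$. Since $W/G$ is zero-dimensional, $P$ and $P'$ are equivalent through a partial isometry in $M_k(C(W/G))$. Conjugating the map of Proposition \ref{prop:Lambda} by it gives an isomorphism $\overline\cA\to\overline\cB$. It is a homeomorphism on bounded sets and satisfies condition (1) of Theorem \ref{thm:lift}. We have $[P]=q[1]+c\beta_X$, so we can choose the sign in Proposition \ref{prop:KK} to get $\kappa[P]=[P']$. The corners are full, so $\kappa$ gives condition (2). Finally $[P]$ is a primitive element of $K_0(\cD_X)\cong\Z^2$, and the UCT gives condition (3).
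\end{proof}

\section{Isomorphism and Morita equivalence classes of $\cA_\theta\rtimes_A\Z$}

A matrix of infinite order is either hyperbolic or conjugate in $GL_2(\Z)$ to $\pm\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$ for a unique $m\ge1$. In the latter case $I\mp A$ has Smith normal form $\diag(m,0)$. So for $\tr A=\pm2$, the relation $A\approx B$ is conjugacy in $GL_2(\Z)$.

\begin{prop}\label{prop:nec}
If $\theta$ is rational and $\cA_\theta\rtimes_A\Z$ is Morita equivalent to $\cA_{\theta'}\rtimes_B\Z$, then $\theta'$ is rational and $A\approx B$.
\end{prop}
\begin{proof}
For irrational angles the crossed product is simple \cite{BCHL}, and for rational angles it is not, by Lemma \ref{lem:corner}. So $\theta'$ is rational. By the same lemma, it suffices to read off the class of $A$ from the Morita equivalence class of $\cD=C(\T^2)\rtimes_S\Z$.

The Pimsner--Voiculescu sequence gives $K_1(\cD)\cong\Z^2\oplus\Z^2/(I-A^{-1})\Z^2$. This determines the Smith normal form of $I-A^{-1}$, and hence whether $\tr A=2$. Assume that $\tr A\ne2$. Then $K_0(\cD)$ is generated by $K_0(C(\T^2))$, so an irreducible representation of dimension $n$ induces a map $K_0(\cD)\to\Z$ with image $n\Z$. The space of irreducible representations of dimension $n$ is therefore a Morita invariant. It is a circle bundle over the space of $S$-orbits of length $n$.

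If $A$ is hyperbolic, these spaces are finite unions of circles. Counting them for $n=1,2$ gives $|2-\tr A|$ and $|4-(\tr A)^2|$, which determine $\tr A$. If $A=-\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$, the fixed points of $S^2$ form $2m$ circles. The map $S$ reflects two of them and exchanges the others in pairs. The space for $n=2$ is then two-dimensional and has $m+1$ components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
By \cite[Theorem 1.1]{BCHL} and Proposition \ref{prop:nec}, we may assume that both angles are rational and that $A\approx B$. If $\tr A\ne2$, an isomorphism forces $\theta'=\pm\theta\pmod\Z$; this is \cite[Proposition 6]{FW}, reproved in \cite[Section 3]{Note}. In every case it forces equal denominators. Indeed, by Lemma \ref{lem:corner} the denominator of $\theta$ is the least dimension of a nonzero representation. It remains to construct the isomorphisms.

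If $A$ is hyperbolic, the group of fixed points of the dual automorphism is isomorphic to $\Z^2/(I-A^{-1})\Z^2$. So Lemma \ref{lem:corner} and Theorem \ref{thm:hyp} apply.

For the other cases we use three elementary isomorphisms. The map $U_{(i,j)}\mapsto(-1)^{i+j+ij}U_{(i,j)}$ replaces $\theta$ by $\theta+1$. For $R\in GL_2(\Z)$, the map $U_\ell\mapsto U_{R\ell}$ replaces $(\theta,A)$ by $(\theta\det R,RAR^{-1})$. Inverting the generator of $\Z$ replaces $A$ by $A^{-1}$. We may thus assume that $A=B=\pm\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$. As $\diag(1,-1)$ conjugates $A$ to $A^{-1}$, the algebra depends only on $\pm\theta$ modulo $\Z$. This settles the case of trace $-2$.

The case of trace $2$ goes back to \cite{FW}, and we include a short argument. Let $\mathcal H(\theta_1,\theta_2)$ be the universal $C^*$-algebra with unitary generators $Z,V_1,V_2$ subject to
$$V_jZV_j^*=e^{2\pi i\theta_j}Z,\qquad V_2V_1=Z^mV_1V_2.$$
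Taking $Z=e^{\pi i\theta}U_1$, $V_1=U_2$ and $V_2$ the canonical unitary shows that $\cA_\theta\rtimes_A\Z\cong\mathcal H(\theta,0)$. The substitutions $V_1\mapsto V_1V_2^{\pm1}$ and $V_2\mapsto V_2V_1^{\pm1}$ preserve the last relation. So $\mathcal H(\theta_1,\theta_2)$ depends only on the $SL_2(\Z)$-orbit of $(\theta_1,\theta_2)$ in $\R^2/\Z^2$. The points of a given finite order form a single orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:morita}]
The irrational case is \cite[Theorem 1.2]{BCHL}, and Proposition \ref{prop:nec} gives necessity in the remaining cases. For rational $\theta$, the algebra $\cA_\theta\rtimes_A\Z$ is Morita equivalent to $\cA_0\rtimes_A\Z$, by \cite{CK} or by Lemma \ref{lem:corner}. Now apply Theorem \ref{thm:iso} with both angles equal to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
We have $C^*(\Z^2\rtimes_A\Z)=\cA_0\rtimes_A\Z$, and the abelianization of the group is $\Z\oplus\Z^2/(I-A^{-1})\Z^2$. So the first assertion is a case of Theorem \ref{thm:iso}.

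Each $A_d$ has determinant $1$ and trace $m^2-2$. The matrix $I-A_d$ has the coprime entries $2$ and $-d$, so its Smith normal form is $\diag(1,m^2-4)$. Hence the $C^*$-algebras are isomorphic. The subgroup $\Z^2$ is the kernel of the map onto the torsion-free part of the abelianization. An isomorphism between two of the groups would therefore conjugate $A_d$ to $A_{d'}^{\pm1}$. The greatest common divisor of the entries of $I+A$ is invariant under conjugation and inversion of $A$, and for $A_d$ it equals $d$. So $d=d'$.
\end{proof}

\begin{rem}
It was shown in \cite{Note} that $\cA_\theta\rtimes_A\Z\cong\cA_{-\theta}\rtimes_A\Z$ when $A$ has a reversing symmetry of determinant $-1$. By Theorem \ref{thm:iso}, no symmetry is needed. We also note that the isomorphisms between the algebras of the different matrices $A_d$ cannot preserve $C(\T^2)$. By Tomiyama's theorem \cite{Tom}, that would make the toral automorphisms flip conjugate.
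\end{rem}

\end{document}
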